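\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\gH}{\mathfrak H}
\newcommand{\sH}{\mathsf H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\bA}{\mathbb A}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\db}{\bar{\mathrm d}}

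\title[Dynamics of the charged Bose gas]{Condensate dynamics driven by fluctuations in the charged Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ bosons in $\R^3$ with charges $\pm1$ and Coulomb interaction. On the length scale $N^{-1/5}$ and the time scale $N^{-2/5}$, we prove that the condensate follows the focusing equation $i\partial_tu=-\Delta u-\frac54J|u|^{1/2}u$, for as long as the logarithmic derivatives of $u$ stay bounded. The mean field vanishes in this system, and the nonlinearity comes entirely from the zero-point energy of the Bogoliubov fluctuations. The result is the time-dependent form of Dyson's $N^{7/5}$ formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the time evolution of $N$ bosons in $\R^3$ which carry charges $e_j=\pm1$ and interact through the Coulomb potential $G(x)=(4\pi|x|)^{-1}$. Our interest is in the force which the fluctuations around a condensate exert on the condensate itself.

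A state is a normalized vector in $\gH^N=\bigotimes^N_{\rm sym}\gH$, where $\gH=L^2(\R^3\times\{\pm1\})$ and the second variable is the charge. The Hamiltonian $\sum_j-\Delta_j+\sum_{i<j}e_ie_jG(x_i-x_j)$ contains no small parameter. If lengths are measured in units of
$$\eps=N^{-1/5}$$
and times in units of $\eps^2$, Schr\"odinger's equation becomes
\begin{equation}\label{eq:Sch}
i\partial_t\Psi_N=H_N\Psi_N,\qquad H_N=\sum_{j=1}^N-\Delta_{x_j}+\eps\sum_{i<j}e_ie_jG(x_i-x_j).
\end{equation}
The operator $H_N$ is self-adjoint on $H^2$ and has form domain $H^1$.

A condensate in which the two charges have the same profile is neutral. Its Hartree potential is zero, so mean-field theory predicts free motion. The gas is nevertheless bound, because the fluctuations around the condensate have negative energy. Building on Foldy's work \cite{Fol}, Dyson \cite{Dys} conjectured that
\begin{equation}\label{eq:Dyson}
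\lim_{N\to\infty}\frac{\inf\operatorname{spec}H_N}{N}=\inf_{\|u\|_{L^2}=1}\cE(u),\qquad \cE(u)=\int_{\R^3}|\nabla u|^2-J|u|^{5/2},
\end{equation}
where
$$J=\frac12\int_{\R^3}\Big(|q|^2+|q|^{-2}-\sqrt{|q|^4+2}\Big)\frac{dq}{(2\pi)^3}>0.$$
In the original units the energy is of order $N^{7/5}$. A lower bound of this order is due to Conlon, Lieb and Yau \cite{CLY}, and \eqref{eq:Dyson} was proved by Lieb and Solovej \cite{LS} and Solovej \cite{Sol}.

We show that Dyson's functional also governs the dynamics. For initial states with the appropriate energy, the one-particle density matrix satisfies
\begin{equation}\label{eq:NLS}
\boxed{\gamma_{\Psi_N(t)}\to|u(t)\rangle\langle u(t)|,\qquad i\partial_tu=-\Delta u-\tfrac54J|u|^{1/2}u.}
\end{equation}
The hypotheses are given in Theorem \ref{thm:main}. The main one is that $u$ has no zeros, in a quantitative sense.

The dynamics of fluctuations around a condensate has been studied since the works \cite{Hep,GV}, see also \cite{GMM}. Lewin, Nam and Schlein \cite{LNS} proved in the $N$-particle space that, in the mean-field regime, the fluctuations follow Bogoliubov's quadratic Hamiltonian. This description has been extended to all orders \cite{BPPS}, to large volumes \cite{PPS}, to long times \cite{NRS,BBM}, and to the Gross--Pitaevskii regime \cite{COS}, in which the effective equation had been derived in \cite{ESY}. In these works the equation for the condensate is fixed by the mean field or by two-body scattering, and the Bogoliubov energy does not enter it to leading order. In physics, equations which contain this energy as a nonlinearity are widely used, notably for quantum droplets \cite{Pet}. To our knowledge, \eqref{eq:NLS} is the first equation of this kind to be derived from the many-body Schr\"odinger equation.

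Our proof uses a relative energy, in the tradition of \cite{Yau,Bre,Ser,GP}. For the condensate alone, it reduces to the relative energy of quantum hydrodynamics \cite{GLT}. Its time derivative involves the stress tensor of the gas, which has to be replaced by the pressure of the Bogoliubov vacuum. Energy bounds allow this only up to the square root of the relative energy, which is too large for Gronwall's lemma. In the derivation of the Euler equations by Nachtergaele and Yau \cite{NY}, the corresponding step rests on an ergodicity hypothesis. Here we prove what is needed. A virial identity for one wave packet of the charge density shows that, on average in time, its kinetic and potential energies are \emph{separately} bounded below by their vacuum values.

Section \ref{sec:main} contains the statements, and Section \ref{sec:comp} relates them to the mean-field regime. A priori bounds are collected in Section \ref{sec:apriori}. The fluctuations are analyzed in Section \ref{sec:Bog}, and the proof is completed in Section \ref{sec:conv}. Initial states are constructed in the appendix.

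\section{Main result}\label{sec:main}

\noindent{\bf Notation.} We write $\Gamma^{(k)}_\Psi$ for the $k$-particle density matrix of $\Psi\in\gH^N$, normalized to have trace one. The operator $\gamma_\Psi$ on $L^2(\R^3)$ is the partial trace of $\Gamma^{(1)}_\Psi$ over the charge. For $\psi\in\gH$ we put $|\psi(x)|^2=\sum_e|\psi(x,e)|^2$. The Fourier transform is $\hat f(q)=\int e^{-iq\cdot y}f(y)\,dy$, and $\db q=dq/(2\pi)^3$. Constants never depend on $N$.

We call a solution $u\in C([0,T];H^2(\R^3))$ of the equation in \eqref{eq:NLS} \emph{regular} if $\|u\|_{L^2}=1$, if $u$ has no zeros, and if $\partial_x^\alpha u/u$ is bounded and continuous on $[0,T]\times\R^3$ for $|\alpha|\le6$.

\begin{theorem}[Dynamics of the charged Bose gas]\label{thm:main}
Let $u$ be a regular solution on $[0,T]$ with $u(0)=u_0$. Let $\Psi_N(t)$ solve \eqref{eq:Sch}, with normalized initial data in $\gH^N\cap H^1$ such that
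\begin{equation}\label{eq:init}
\lim_{N\to\infty}\av{u_0,\gamma_{\Psi_N(0)}u_0}=1,\qquad \limsup_{N\to\infty}\frac{\av{\Psi_N(0),H_N\Psi_N(0)}}N\le\cE(u_0).
\end{equation}
Then
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\ \sup_{0\le t\le T}\Tr\Big|\gamma_{\Psi_N(t)}-|u(t)\rangle\langle u(t)|\Big|=0.
\end{equation}
\end{theorem}

No particular form is assumed for the correlations in $\Psi_N(0)$. They are enforced by the energy condition, which a neutral Hartree state does not satisfy: its energy per particle is $\|\nabla u_0\|^2>\cE(u_0)$. The assumptions can always be met.

\begin{proposition}[Initial states]\label{prop:init}
For every $u_0$ as in Theorem \ref{thm:main}, there are states satisfying \eqref{eq:init}.
\end{proposition}

By \eqref{eq:main}, only a vanishing fraction of the particles is outside the condensate. These particles still carry a finite part of the energy.

\begin{corollary}[Energy of the fluctuations]\label{cor:energy}
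In the setting of Theorem \ref{thm:main}, the kinetic and the Coulomb energy per particle converge, weakly as functions of $t\in[0,T]$, to
$$\int|\nabla u(t)|^2+\frac J4\int|u(t)|^{5/2}\qquad\text{and}\qquad-\frac{5J}4\int|u(t)|^{5/2}.$$
\end{corollary}

\begin{remark}[Regular solutions]
Let $u_0$ be a normalized multiple of $\av x^{-4}e^{f(x)}$, with any complex $f\in C_c^\infty(\R^3)$. By a theorem of Cazenave and Naumkin \cite{CN}, there is a solution on some interval $[0,T]$ for which $\av x^4\partial^\alpha u$ is bounded for $|\alpha|\le6$ and $\av x^4|u|$ is bounded below. This solution is regular. No smallness is involved, and such data are dense in the unit sphere of $L^2$.
\end{remark}

\begin{remark}[Limitations]
The absence of zeros plays the role of the smoothness assumption in hydrodynamic limits. We do not know whether \eqref{eq:main} persists once zeros have formed. The proof uses compactness and gives no rate. The relative phase of the two charge components is not described.
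\end{remark}

\section{Comparison with the mean-field regime}\label{sec:comp}

The fluctuations live on the length scale $\eps$. In the variables $y_j=x_j/\eps$ we have $\eps^2H_N=\sH=\sT+\sW$, where
$$\sT=\sum_j-\Delta_{y_j},\qquad \sW=\eps^2\sum_{i<j}e_ie_jG(y_i-y_j).$$
Thus $i\eps^2\partial_t\Psi_N=\sH\Psi_N$ and $N^{-1}H_N=\eps^3\sH$. There are about $\eps^{-2}$ particles per unit volume and the coupling constant is $\eps^2$. Locally, this is the scaling of \cite{LNS}. However, the volume is now of order $\eps^{-3}$, and the dynamics of $\sH$ has to be followed for a time of order $\eps^{-2}$. An error bound which grows exponentially in this time, as in \cite{LNS}, is of no use.

The density and the charge fluctuation are described by the measures
$$n=\eps^2\sum_j\delta_{y_j},\qquad\sigma=\eps\sum_je_j\delta_{y_j}.$$
We write $n(f)$ and $\sigma(f)$ for their integrals against $f$. In Bogoliubov's approximation at constant density $\nu$, the mode of $\sigma$ with momentum $q$ is a harmonic oscillator. Its frequency $\omega$, its variance $S$ in the ground state, and an auxiliary quantity $\beta$ are given by
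\begin{equation}\label{eq:omega}
\omega=\sqrt{|q|^4+2\nu},\qquad S=\frac{\nu|q|^2}\omega,\qquad\beta=\frac{\omega-|q|^2}2 .
\end{equation}
Note that $\beta^2+\beta|q|^2=\nu/2$. The total, potential and kinetic energies per unit volume are
\begin{equation}\label{eq:vac}
\begin{gathered}
\int\Big(\beta-\frac\nu{2|q|^2}\Big)\db q=-J\nu^{5/4},\qquad
\int\frac{S-\nu}{2|q|^2}\,\db q=-\frac{5J}4\nu^{5/4},\\
\int\Big(\beta-\frac S{2|q|^2}\Big)\db q=\frac J4\nu^{5/4}.
\end{gathered}
\end{equation}
The first identity follows by scaling, the second by applying $\nu\partial_\nu$ to the first, and the third by subtraction. The first two integrands are negative, and the third equals $\beta^2/\omega\ge0$.

\section{A priori bounds}\label{sec:apriori}

In this section and the next, wave functions are expressed in the variables $y_j$, unless stated otherwise. For a function $X$ of the positions and charges, $\av X$ is its expectation with respect to $|\Psi|^2$. Put $\xi=(\xi_j)=\nabla\Psi/\Psi$, so that $\av{|\xi|^2}=\av\sT$. For a real vector field $Y$ on $\R^{3N}$, integration by parts gives
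\begin{equation}\label{eq:ibp}
\av{\dv Y}=-2\Re\av{Y\cdot\xi}.
\end{equation}
We also use the local kinetic energy $\tau_{z,\ell}=\sum_{j:|y_j-z|<\ell}|\xi_j|^2$, for which $\int\tau_{z,\ell}\,dz=\frac{4\pi}3\ell^3|\xi|^2$.

\subsection{Short distances}
Let $B(x)$ be a Lipschitz field of real symmetric $3\times3$ matrices with $C^{-1}\le B\le C$. Define
\begin{equation}\label{eq:WB}
\sW_B=\frac{\eps^2}2\sum_{i\ne j}e_ie_j\int\nabla G(z-y_i)\cdot B(\eps z)\nabla G(z-y_j)\,dz,
\end{equation}
so that $\sW_1=\sW$. We decompose the interaction over balls, in the spirit of \cite{FL}, but with functions of mean zero. Fix a radial $\phi\ge0$, smooth and supported in the open unit ball, with $\int_0^\infty r^3\hat\phi(r)^2dr=1$. Put $\phi_\ell=\ell^{-3}\phi(\cdot/\ell)$ and
$$\sW_{B,\ell}=\frac{\eps^2\ell^4}2\sum_{i\ne j}e_ie_j\int\nabla\phi_\ell(z-y_i)\cdot B(\eps z)\nabla\phi_\ell(z-y_j)\,dz.$$
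Taking Fourier transforms shows that $\sW=\int_0^\infty\sW_{1,\ell}\,d\ell/\ell$.

\begin{lemma}[Short distances]\label{lem:UV}
For $0<\ell\le1$ we have $\sW_{B,\ell}\ge-C\ell^{1/2}(\sT+\eps^{-3})$.
\end{lemma}

\begin{proof}
Fix $z$ and write $B=B(\eps z)$. Let $k$ be the number of particles with $|y_j-z|<\ell$, and put
$$m=\eps^2k,\qquad p_j=\eps e_j(\nabla\phi)\Big(\frac{y_j-z}\ell\Big),\qquad p=\sum_jp_j,\qquad X=\sum_{i\ne j}p_i\cdot Bp_j .$$
Then $\sW_{B,\ell}=\frac12\ell^{-4}\int X\,dz$. We have $X=0$ if $k\le1$, and $X\ge c|p|^2-Cm$ in all cases. Let $\chi\in[0,1]$ be a function of $k$ which vanishes for $k\le1$, and set
$$Y_j=\chi\,\ell\eps e_j\,\phi\Big(\frac{y_j-z}\ell\Big)B(p-p_j).$$
As a function of $y_j$, the number $k$ is constant on the support of $Y_j$. Hence $\dv Y=\chi X$. Moreover $|Y|^2\le C_1\chi^2\ell^2m(|p|^2+\eps^2)$, so \eqref{eq:ibp} gives
$$\av{\chi X}\ge-\ell^2\av{\tau_{z,\ell}}-C_1\av{\chi^2m(|p|^2+\eps^2)}.$$
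For $k\ge2$ choose $\chi=(1-C_1m/c)_+$. The term containing $|p|^2$ is then absorbed by $(1-\chi)X$. Since $\eps^2\le m$ and $m\min(1,m)\le m^{3/2}$, we obtain
$$\av X\ge-\ell^2\av{\tau_{z,\ell}}-C\av{m^{3/2}1_{k\ge2}}.$$
Let $k_j$ be the number of other particles within distance $2\ell$ of $y_j$, and let $U_j=(\eps^2\ell^{-3}k_j)^{1/2}$. Then
$$\int m^{3/2}1_{k\ge2}\,dz\le C\ell^{9/2}\eps^2\sum_jU_j .$$
For fixed positions of the other particles, $\int U_j^2\,dx_j\le C\eps^5N=C$. Sobolev's inequality in the variable $x_j$ gives $U_j\le C(1-\Delta_{x_j})$. Thus $\eps^2\sum_jU_j\le C(\eps^{-3}+\sT)$, and the lemma follows by integrating over $z$.
\end{proof}

For the scales $\ell\ge\delta$ we complete the square by adding the terms $i=j$, whose total size is $C\delta^{-1}\eps^{-3}$. For $\delta\le1$ this gives
$$\sH\ge\sT-C\delta^{1/2}(\sT+\eps^{-3})-C\delta^{-1}\eps^{-3}+c\int_{|k|\le1/\delta}\frac{|\hat\sigma(k)|^2}{|k|^2}\,dk.$$
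Choosing $\delta$ small, we recover the bound $H_N\ge-CN$ of \cite{CLY}. We also see that every state with $\av{H_N}\le CN$ satisfies
\begin{equation}\label{eq:apriori}
\eps^3\av\sT\le C,\qquad\eps^3\int\frac{\av{|\hat\sigma(k)|^2}}{|k|^2(1+\ell^2|k|^2)}\,dk\le C(1+\ell^{-1})\quad\text{for all }\ell>0 .
\end{equation}
For the second bound with $\ell\le1$, sum the estimates for $\delta=2^{-p}\ell$, $p\ge0$, with weights $4^{-p}$.

\begin{lemma}[Reduction to bounded scales]\label{lem:red}
If $\av{H_N}\le CN$ and $0<\delta<1$, then
$$\eps^3\av{\sW_B}\ge\eps^3\int_\delta^{1/\delta}\av{\sW_{B,\ell}}\frac{d\ell}\ell-C\delta^{1/2}-C_\delta\,\eps\log N .$$
\end{lemma}

\begin{proof}
Let $\Upsilon_\ell=\ell^2\Delta\phi_\ell$, so that $\int_0^\infty\hat\Upsilon_\ell^2\,d\ell/\ell=1$. Write $\mathsf b(z)=B(\eps z)^{1/2}$ and $F_\ell(\cdot,y)=\Upsilon_\ell*(\mathsf b\,\nabla G(\cdot-y))$. By Calder\'on's reproducing formula,
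$$\sW_B=\int_0^\infty\sW'_\ell\,\frac{d\ell}\ell,\qquad \sW'_\ell=\frac{\eps^2}2\sum_{i\ne j}e_ie_j\int F_\ell(z,y_i)\cdot F_\ell(z,y_j)\,dz.$$
Write $F_\ell=F^0_\ell+F^1_\ell$ with $F_\ell^0(z,y)=-\ell^2\mathsf b(z)\nabla\phi_\ell(z-y)$ and $F^1_\ell(\cdot,y)=[\Upsilon_\ell*,\mathsf b]\nabla G(\cdot-y)$. Replacing $F_\ell$ by $F^0_\ell$ turns $\sW'_\ell$ into $\sW_{B,\ell}$. We distinguish three ranges.

If $\ell\ge1/\delta$, we use $|F_\ell|\le C(\ell+|z-y|)^{-2}$. Completing the square gives $\sW'_\ell\ge-C\eps^{-3}/\ell$.

Let $1/N\le\ell\le1/\delta$. The kernel of $[\Upsilon_\ell*,\mathsf b]$ is supported in $|z-y|\le\ell$. This kernel and $\ell$ times its $y$-gradient are bounded by $C\eps\ell^{-2}$. Hence, for any vector field $E$,
$$\|\Upsilon_\ell*E\|_{L^2}+(\eps\ell)^{-1}\|[\Upsilon_\ell*,\mathsf b]E\|_{L^2}\le C\|(1-\ell^2\Delta)^{-1/2}E\|_{L^2}.$$
We apply this to $E=\nabla G*\sigma$ for the full double sum, and to $E=\nabla G(\cdot-y_j)$ for its diagonal. By \eqref{eq:apriori}, $\eps^3\av{|\sW'_\ell-\sW_{B,\ell}|}\le C_\delta\eps$.

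If $\ell\le1/N$, we use $|F^0_\ell|\le C\ell^{-2}1_{|z-y|\le\ell}$ and $|F^1_\ell|\le C\eps\ell(\ell+|z-y|)^{-2}$. These give
$$|\sW'_\ell-\sW_{B,\ell}|\le C\eps^2\ell^2\sum_{i\ne j}(1+|y_i-y_j|^{-2}).$$
By Hardy's inequality and \eqref{eq:apriori}, the expectation is at most $C\eps^2\ell^2N^2$.

It remains to integrate over $\ell$ and to apply Lemma \ref{lem:UV} for $\ell\le\delta$.
\end{proof}

\subsection{The local density}
Let $I$ be a bounded interval. We call a measurable family of states $(\Psi_N(t))_{t\in I}$ \emph{admissible} if $\av{H_N}\le CN$ and the one-particle densities in the variable $x$ are tight, both uniformly in $N$ and $t$. No evolution equation is required.

By \eqref{eq:apriori}, the matrices $\Gamma^{(k)}_{\Psi_N(t)}$ of an admissible family, taken in the variables $x_j$, stay in a compact subset of the trace class. Along a subsequence they converge weakly in $t$, for every $k$, to a consistent sequence of states. By the quantum de Finetti theorem \cite{HM} (see also \cite{LNR}), such a sequence has the form $\int|\psi^{\otimes k}\rangle\langle\psi^{\otimes k}|\,d\mu_t(\psi)$, with a probability measure $\mu_t$ on the unit sphere of $\gH$. Here $\int\|\nabla\psi\|^2d\mu_t\le C$. We write
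$$\bE[X]=\int_I\int X(t,\psi)\,d\mu_t(\psi)\,dt.$$
The convergence holds against bounded operators and, by the kinetic bound, also against operators which contain one derivative. In particular, for bounded $f$, the moments of $N^{-1}\sum_jf(x_j)$ converge weakly in $t$ to those of $\int f|\psi|^2$.

\begin{lemma}[Local density]\label{lem:density}
Let $\zeta\in C_c^\infty(\R^3)$ with $\int\zeta=1$, and put $n_z=n(\zeta(\cdot-z))$. For an admissible family, for $f\in C_c^\infty(\R^3)$ and $K>0$,
\begin{equation}\label{eq:oneblock}
\eps^3\int_{|\eps z|\le K}\Big\langle\Big|n(f(\cdot-z))-n_z\int f\Big|\Big\rangle dz\le C\eps .
\end{equation}
If $a(t,x,\nu)$ is bounded, and Lipschitz in $\nu$ uniformly in $(t,x)$, then
\begin{equation}\label{eq:twoblock}
\eps^3\int_I\int_{|\eps z|\le K}\av{a(t,\eps z,n_z)}\,dz\,dt\to\bE\int_{|x|\le K}a(t,x,|\psi(x)|^2)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
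A test function of mean zero is the divergence of a test vector field. For \eqref{eq:oneblock} it is therefore enough to estimate $X=n(\partial_1f(\cdot-z))$. Apply \eqref{eq:ibp} to $Y_j=\eps^2\tanh(X/\eps)f(y_j-z)(1,0,0)$. If $f$ is supported in the ball of radius $\ell$, this gives
$$\av{|X|}\le\eps+\av{X\tanh(X/\eps)}\le C\eps\big\langle1+n(1_{|\cdot-z|<\ell})+\tau_{z,\ell}\big\rangle.$$
Integrating over $z$ proves \eqref{eq:oneblock}.

In particular, the gradient of $x\mapsto n_{x/\eps}$ is bounded in $L^1_{\rm loc}$, in expectation. Convolving this function with a mollifier $\varphi$ of radius $r$ thus changes the left side of \eqref{eq:twoblock} by at most $Cr$. The convolution equals $N^{-1}\sum_j\varphi(x-x_j)+O(\eps)$, whose moments converge to those of $\varphi*|\psi|^2(x)$. We let $N\to\infty$ and then $r\to0$.
\end{proof}

\section{The Bogoliubov fluctuations}\label{sec:Bog}

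Let $b(t,x)$ be a bounded Lipschitz complex vector field and $D=\nabla_x-b$. Let $A(t,x)$ and $B(t,x)$ be Lipschitz fields of real symmetric matrices with $C^{-1}\le A,B\le C$. Put
$$T_A=\sum_jD_j^*A(t,x_j)D_j,\qquad W_B=\eps^{-2}\sW_B .$$
Thus $W=W_1$ is the interaction term of $H_N$. The following bounds are the core of the paper.

\begin{proposition}[Lower bounds]\label{prop:lower}
Let $(\Psi_N(t))_{t\in I}$ be admissible, with limit $\mu_t$. Then
\begin{equation}\label{eq:static}
\liminf_{N\to\infty}\int_I\frac{\av{T_1+W}}N\,dt\ge\bE\Big[\|D\psi\|^2-J\int|\psi|^{5/2}\Big].
\end{equation}
If in addition $\Psi_N(t)$ solves \eqref{eq:Sch}, and $A\ge\frac12\|A\|$ pointwise, then
\begin{align}
\liminf_{N\to\infty}\int_I\frac{\av{T_A}}N\,dt&\ge\frac J4\,\bE\int\frac{\Tr A}3|\psi|^{5/2},\label{eq:kin}\\
\liminf_{N\to\infty}\int_I\frac{\av{W_B}}N\,dt&\ge-\frac{5J}4\,\bE\int\frac{\Tr B}3|\psi|^{5/2}.\label{eq:pot}
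\end{align}
\end{proposition}

Inequality \eqref{eq:static} is a version of the lower bound of \cite{LS}. The other two inequalities are false for general admissible families, and they depend on the dynamics.

\subsection{Wave packets}
We use parameters $K\ge2$, $0<\kappa<1/2$ and $R\ge1$. The limits are taken in the order $N\to\infty$, $R\to\infty$, $\kappa\to0$, with $K$ fixed. Constants $C$ may depend on $K$, and constants $C_R$ also on $R$ and $\kappa$.

Fix a real smooth $g$ supported in the unit ball, with $\|g\|_{L^2}=1$, and let $g_R=R^{-3/2}g(\cdot/R)$. For $z,q\in\R^3$ and $\vartheta\in[0,2\pi]$ define
\begin{align*}
f(y)&=\sqrt2\,g_R(y-z)\sin(q\cdot(y-z)+\vartheta),&s&=\sigma(f),\\
\tilde f(y)&=\sqrt2\,g_R(y-z)\cos(q\cdot(y-z)+\vartheta),&\Xi&=\eps\sum_je_j\tilde f(y_j)\xi_j\in\mathbb C^3 .
\end{align*}
We average over all these variables by means of the finite measure
$$\bA[X]=\int_Idt\ \eps^3\!\int_{|\eps z|\le K}dz\int_{1/K\le|q|\le K}\db q\int_0^{2\pi}\frac{d\vartheta}{2\pi}\,\av X .$$

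A \emph{remainder} is a family $r(\cdot-z)$, depending on $q$ and $\vartheta$, such that
$$|\hat r(k)|\le C\sum_\pm\av{k\mp q}^C|k\mp q|\,|\hat g_R(k\mp q)|.$$
Examples are $\Delta f+|q|^2f$, $\nabla\tilde f+qf$, and $\phi_\ell*\nabla\tilde f+\hat\phi(\ell q)qf$ for bounded $\ell$. By Plancherel's theorem, $\int\sigma(r(\cdot-z))^2dz=\int|\hat r|^2|\hat\sigma|^2\,\db k$. The integral of $|\hat r(k)|^2$ over $|q|\le K$ is at most $CR^{-2}\av k^{-4}$. Hence \eqref{eq:apriori} gives the first of the bounds
\begin{equation}\label{eq:rem}
\bA[\sigma(r)^2]\le CR^{-2},\qquad\bA[s^2]\le C,
\end{equation}
and the second is proved in the same way.

Define $n_z$ as in Lemma \ref{lem:density}, with $\zeta\ge0$ supported in $|y|<4R$ and positive on $|y|\le3R$. On the event $n_z\le K$, at most $C_R\eps^{-2}$ particles lie within distance $3R$ of $z$. Let $o_z$ be the supremum of $|n(f')-n_z\int f'|$ over all $f'$ supported in that ball with $\|f'\|_{C^1}\le1$. By \eqref{eq:oneblock} and the Arzel\`a--Ascoli theorem,
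\begin{equation}\label{eq:osc}
o_z1_{n_z\le K}\le C_R,\qquad\lim_{N\to\infty}\bA[o_z^21_{n_z\le K}]=0 .
\end{equation}

Choose an even smooth $\eta\ge0$ supported in the unit ball, with $\int\eta=1$, $\hat\eta\ge0$, and $\hat\eta(q)\ge1-\kappa$ for $|q|\le K$. Take a sufficiently fine finite net $(z_i)$ in the ball of radius $R$. Let $\chi_1\in[0,1]$ be a smooth cutoff which requires all the variables $\eta*n(z+z_i)-n_z$ to be small. By \eqref{eq:oneblock} we have $\bA[1-\chi_1]\to0$. We can arrange that
$$\eta*n(y)\le(1+\kappa)n_z\quad\text{for }|y-z|\le R$$
whenever $\chi_1\ne0$ and $1/K\le n_z\le K$. On this event, for arbitrary vectors $\xi'_j$,
\begin{multline}\label{eq:Bessel}
\int\db q\int\frac{d\vartheta}{2\pi}\,\hat\eta(q)\Big|\eps\sum_je_j\tilde f(y_j)\xi'_j\Big|^2\\
\le(1+\kappa)\,n_z\sum_jg_R(y_j-z)^2|\xi'_j|^2 .
\end{multline}
Indeed, the left side is the quadratic form of the matrix $\eps^2\eta(y_i-y_j)$ at the vector $(e_jg_R(y_j-z)\xi_j')$, and Schur's test applies. The same inequality holds with a derivative of $g_R$ in place of $g_R$.

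A \emph{weight} is a real function $a(t,x,q,\nu)$ which vanishes unless $1/K\le\nu\le K$, and which is bounded together with $\partial_ta$, $\partial_\nu a$ and $\partial^2_\nu a$. It does not depend on $N$, $R$ or $\kappa$. We evaluate it at $(t,\eps z,q,n_z)$ and put $\chi=a\chi_1$. We write $X\approx X'$ if $\bA[\chi(X-X')]$ tends to zero in the iterated limit, for every weight. We write $X\gtrsim X'$ if the lower limit is nonnegative for every nonnegative weight. These relations can be multiplied by the coefficients in \eqref{eq:omega}, taken at $\nu=n_z$, and by the entries of $A$ and $B$.

From \eqref{eq:Bessel} and \eqref{eq:apriori} we get
\begin{equation}\label{eq:Xi}
\begin{gathered}
\bA[|\chi|\,|\Xi|^2]\le C,\\
\bA\Big[|\chi|\Big(|\nabla s\cdot\xi-q\cdot\Xi|^2+\big|\nabla\sigma(\Delta f)\cdot\xi+|q|^2q\cdot\Xi\big|^2\Big)\Big]\le CR^{-2}.
\end{gathered}
\end{equation}
Here $\nabla s$ and $\nabla\sigma(\Delta f)$ are gradients in $\R^{3N}$.

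The following bounds hold on the support of $\chi$, for test functions $f'$ supported within distance $3R$ of $z$, with constants depending on $f'$:
\begin{equation}\label{eq:calc}
\begin{gathered}
|n(f')|+|\nabla\sigma(f')|+\eps|\sigma(f')|\le C_R,\\
|\nabla n(f')|+|\nabla n_z|+\|\nabla^2\sigma(f')\|\le C_R\eps .
\end{gathered}
\end{equation}
For $\nabla n_z$ we used $|\nabla\zeta|^2\le C_R\zeta$. We also note the identities
\begin{equation}\label{eq:calc2}
\begin{gathered}
\Delta\sigma(f')=\sigma(\Delta f'),\qquad|\nabla\sigma(f')|^2=n(|\nabla f'|^2),\\
\nabla\sigma(f')\cdot\nabla n(f'')=\eps^2\sigma(\nabla f'\cdot\nabla f'').
\end{gathered}
\end{equation}

Finally, let $\theta\in[0,1]$ be an even function in $C_c^\infty(\R)$, equal to one on $[-1/\kappa,1/\kappa]$, with $|s\theta'|+|s^2\theta''|\le\kappa$. A logarithmic cutoff has these properties. Its primitive $h(s)=\int_0^s\theta$ is bounded and satisfies $|h-s\theta|\le\kappa|s|$. We write $\theta=\theta(s)$ and $h=h(s)$. By \eqref{eq:rem}, every function bounded by $C\kappa(1+s^2)$ is $\approx0$. In particular $\theta\approx1$.

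\begin{lemma}[Integration by parts]\label{lem:ibp}
Let $F$ be a bounded function with bounded derivative, which may depend on $\kappa$. For $w\in\R^3$,
\begin{equation}\label{eq:ibpF}
2F(s)\Re(w\cdot\Xi)\approx(w\cdot q)\big(sF(s)-n_zF'(s)\big).
\end{equation}
In particular,
\begin{equation}\label{eq:ibps}
2\theta s\Re(w\cdot\Xi)\approx\theta\,(w\cdot q)(s^2-n_z).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:ibp} to $Y_j=\chi F(s)\eps e_j\tilde f(y_j)w$. By \eqref{eq:calc},
$$\dv Y=\chi F(s)\sigma(w\cdot\nabla\tilde f)+\chi F'(s)\,n(\tilde f\,w\cdot\nabla f)+O(C_R\eps).$$
By \eqref{eq:rem}, we may replace $\sigma(w\cdot\nabla\tilde f)$ by $-(w\cdot q)s$. By \eqref{eq:osc}, we may replace $n(\tilde f\,w\cdot\nabla f)$ by $n_z\int\tilde f\,w\cdot\nabla f$. The last integral tends to $w\cdot q$ as $R\to\infty$, uniformly for $1/K\le|q|\le K$. This proves \eqref{eq:ibpF}. For \eqref{eq:ibps} take $F=s\theta$.
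\end{proof}

\subsection{Equipartition}
We first compute the Coulomb force on a wave packet.

\begin{lemma}[Coulomb force]\label{lem:force}
For an admissible family, $h\,\nabla s\cdot\nabla\sW\approx h\,n_zs$.
\end{lemma}

\begin{proof}
Fix $R$ and $\kappa$, and put $F=\chi h$. Then $|F|\le C_R$ and $|\nabla_jF|\le C_R\eps$. Let $Q$ be the ball of radius $R$ around $z$. For $\delta\le1$ write $G=G*\phi_\delta/\hat\phi(0)+G^\delta$. By Newton's theorem, $0\le G^\delta\le G\,1_{|y|\le\delta}$. Moreover $|\hat G^\delta(k)|^2\le C\delta^2|k|^{-2}(1+\delta^2|k|^2)^{-1}$. Hence \eqref{eq:apriori} gives
$$V:=\|G^\delta*\sigma\|_{L^2(Q)},\qquad\bA[V^2]\le C_R\delta .$$
With $E=\nabla(G-G^\delta)*\sigma$ and $U_j=\eps\sum_{i\ne j}e_iG^\delta(\cdot-y_i)$, we have
$$\nabla s\cdot\nabla\sW=n(\nabla f\cdot E)+\eps^2\sum_j\nabla f(y_j)\cdot\nabla U_j(y_j).$$
There is no self-interaction in the first term, because $\nabla(G-G^\delta)(0)=0$.

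By \eqref{eq:apriori} and Sobolev's inequality, $\bA[\|E\|^2_{C^1(Q)}]\le C_{R,\delta}$. By \eqref{eq:osc}, the first term can therefore be replaced by
$$n_z\int\nabla f\cdot E=n_zs+n_z\int\Delta f\,(G^\delta*\sigma)=n_zs+O(C_RV).$$

In the second term we integrate by parts in $y_j$. After multiplication by $F$, its expectation is bounded by
\begin{equation}\label{eq:sing}
C_R\,\eps^2\sum_j\av{1_j|U_j(y_j)|(1+|\xi_j|)}.
\end{equation}
Here $1_j$ indicates that $y_j\in Q$ and that at most $C_R\eps^{-2}$ other particles lie within distance $2R$ of $z$. On this event $|U_j|^p\le C_R\eps^{2-p}\sum_i|\cdot-y_i|^{-2}$ on $Q$ for $p=1,2$, the sum running over those particles. Split a function $\varphi\in H^1(Q)$ into its mean and the rest, and apply the Hardy and Poincar\'e inequalities to the rest. This gives
$$\int_Q|U_j|^p|\varphi|^2\le C_R\|U_j\|^p_{L^2(Q)}\int_Q|\varphi|^2+C_R\eps^{-p}\int_Q|\nabla\varphi|^2 .$$
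We use this in the variable $y_j$. Since $\|U_j\|_{L^2(Q)}\le V+C\eps$ and $\eps^2\sum_j1_j\le C_R$, we find
$$\eps^2\sum_j\av{1_j|U_j(y_j)|^p}\le C_R\av{(V+\eps)^p}+C_R\eps^{2-p}\av{\tau_{z,R}}.$$
By the Cauchy--Schwarz inequality, \eqref{eq:sing} is at most $C_R\av V+C_R\eps\av{1+V^2+\tau_{z,R}}$.

Altogether, $\limsup_N|\bA[F(\nabla s\cdot\nabla\sW-n_zs)]|\le C_R\delta^{1/2}$, and $\delta$ is arbitrary.
\end{proof}

The next lemma is the only place in this section where Schr\"odinger's equation is used.

\begin{lemma}[Equipartition]\label{lem:equi}
If the admissible family solves \eqref{eq:Sch}, then
\begin{equation}\label{eq:equi}
2\theta\,|q\cdot\Xi|^2\approx\theta\big((|q|^4+n_z)s^2-|q|^4n_z\big).
\end{equation}
\end{lemma}

\begin{proof}
For a real vector field $Y$ with two bounded spatial derivatives, the virial identity reads
\begin{multline*}
\eps^2\frac d{dt}\Im\av{Y\cdot\xi}-\eps^2\Im\av{\partial_tY\cdot\xi}\\
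=2\Re\av{\bar\xi\cdot(\nabla Y)\xi}+\Re\av{\nabla\dv Y\cdot\xi}-\av{Y\cdot\nabla\sW}.
\end{multline*}
It holds for data in $H^2$ by direct computation. It extends to $H^1$, because $|\nabla\sW|$ is form bounded by Hardy's inequality. We take $Y=\chi h\nabla s$ and average. The left side then contributes at most $C_R\eps^2$.

By \eqref{eq:calc},
$$\bar\xi\cdot(\nabla Y)\xi=\chi\theta|\nabla s\cdot\xi|^2+O(C_R\eps\,\tau_{z,4R}).$$
By \eqref{eq:calc2}, $\dv Y=\chi\theta\,n(|\nabla f|^2)+\chi h\,\sigma(\Delta f)+h\nabla s\cdot\nabla\chi$. Using \eqref{eq:calc} and \eqref{eq:calc2} once more, we get
\begin{multline*}
\nabla\dv Y\cdot\xi=\chi\big(\theta'n(|\nabla f|^2)+\theta\sigma(\Delta f)\big)\nabla s\cdot\xi+\chi h\,\nabla\sigma(\Delta f)\cdot\xi\\
+O\big(C_R\eps(1+|\sigma(\Delta f)|)\tau_{z,4R}^{1/2}\big).
\end{multline*}
The averages of both error terms vanish as $N\to\infty$. In the main terms, \eqref{eq:rem}, \eqref{eq:osc} and \eqref{eq:Xi} allow us to make the replacements
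\begin{gather*}
n(|\nabla f|^2)\to n_z|q|^2,\qquad\sigma(\Delta f)\to-|q|^2s,\\
\nabla s\cdot\xi\to q\cdot\Xi,\qquad\nabla\sigma(\Delta f)\cdot\xi\to-|q|^2q\cdot\Xi .
\end{gather*}
Together with Lemma \ref{lem:force}, this yields
$$2\theta|q\cdot\Xi|^2+F\Re(q\cdot\Xi)-n_zsh\approx0,\qquad F=|q|^2(n_z\theta'-s\theta-h).$$
Now $F=-2|q|^2s\theta+O(\kappa(1+|s|))$ and $\partial_sF=-2|q|^2\theta+O(\kappa)$. Hence \eqref{eq:ibpF} gives $F\Re(q\cdot\Xi)\approx|q|^4\theta(n_z-s^2)$. Since $sh\approx\theta s^2$, the claim follows.
\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $a$ be a weight with $0\le a\le1$. Below, $o(1)$ refers to the iterated limit.

\medskip\noindent{\bf Kinetic energy.}
If $A=1$, let $P$ be the projection in $\gH$ onto a finite-dimensional space of test functions. For general $A$, let $P=0$. With $\xi'_j=\eps((1-P)D)_j\Psi_N/\Psi_N$ we have
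$$N^{-1}\av{T_A}\ge\Tr(D^*PD\,\Gamma^{(1)}_{\Psi_N})+\eps^3\sum_j\av{|A(t,x_j)^{1/2}\xi_j'|^2}.$$
The time integral of the first term converges to $\bE\|PD\psi\|^2$. In the second term we insert $\int g_R(y_j-z)^2dz=1$ and replace $A(t,x_j)$ by $A(t,\eps z)$, at a cost $C_R\eps$. We then apply \eqref{eq:Bessel}. This produces the vector
$$\Xi'=\Xi-\eps\,\sigma(\tilde f\,b(t,\eps\,\cdot))-\eps^2\Psi_N^{-1}\sum_je_j\tilde f(y_j)(PD)_j\Psi_N .$$

We claim that $\bA[\chi|\Xi'-\Xi|^2]=o(1)$. For the term containing $b$, write $b(t,\eps y)=b(t,\eps z)+O(\eps R)$. On the support of $\chi$ this term is at most $C_R\eps(1+|\sigma(\tilde f)|)$, which is negligible.

For the last term we work in the variables $x_j$. The operator in it is a finite sum of terms $\eps^2\mathsf a^\dagger(\varphi)\mathsf a(\varphi')$, where $\mathsf a^\dagger,\mathsf a$ are the creation and annihilation operators. Here $\varphi'$ is bounded in $\gH$, and $\varphi(x,e)=e\tilde f(x/\eps)\varphi_0(x,e)$ with a fixed test function $\varphi_0$. The commutation relations give
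$$\|\eps^2\mathsf a^\dagger(\varphi)\mathsf a(\varphi')\Psi_N\|^2\le C\eps^4N\big(\|\varphi\|^2+N\av{\varphi,\Gamma^{(1)}_{\Psi_N}\varphi}\big).$$
We have $\|\varphi\|^2\le C\eps^3$. For $\psi\in H^1$, Plancherel's theorem gives
$$\eps^3\int|\av{\varphi,\psi}|^2dz\le C\eps^6\Big(\Big|\int\tilde f\Big|^2+C_R\eps^2\Big)\|\psi\|^2_{H^1}.$$
Since $\eps^{10}N^2=1$, and $\int\tilde f\to0$ uniformly as $R\to\infty$, the claim follows. We have shown that
\begin{equation}\label{eq:K1}
\int_I\frac{\av{T_A}}N\,dt\ge\bE\|PD\psi\|^2+\bA\Big[\chi\theta\,\frac{\bar\Xi\cdot A\Xi}{n_z}\Big]-o(1).
\end{equation}

\medskip\noindent{\bf Potential energy.}
We start from Lemma \ref{lem:red} and set
$$m_\delta(q)=\int_{\delta|q|}^{|q|/\delta}r^3\hat\phi(r)^2dr\in[0,1].$$
The operator $\sW_{B,\ell}$ equals $\frac12\ell^4\int|B^{1/2}V|^2$ with $V=\nabla\phi_\ell*\sigma$, minus the terms $i=j$. After multiplication by $\eps^3$ and integration over $\ell$ and $t$, the expectation of the latter converges to
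$$\Sigma=\bE\iint m_\delta(q)\frac{q\cdot Bq}{2|q|^4}\,|\psi(x)|^2\,\db q\,dx.$$
In the square we again insert $\int g_R^2=1$ and freeze $B$ at $\eps z$. We then use
$$\int g_R(y-z)^2|V(y)|^2dy=\int\db q\int\frac{d\vartheta}{2\pi}\Big|\int\tilde fV\Big|^2,$$
with $B(t,\eps z)^{1/2}V$ in place of $V$. We have $\int\tilde fV=-\sigma(\phi_\ell*\nabla\tilde f)=\hat\phi(\ell q)\,q\,s+\sigma(r)$, where $r$ is a remainder. By \eqref{eq:rem},
\begin{equation}\label{eq:P1}
\int_I\frac{\av{W_B}}N\,dt\ge\bA\Big[\chi\theta\,m_\delta\frac{q\cdot Bq}{2|q|^4}s^2\Big]-\Sigma-C\delta^{1/2}-o(1).
\end{equation}
The constant in front of $\delta^{1/2}$ does not depend on $K$.

\medskip\noindent{\bf One mode.}
Take $\omega,S,\beta$ from \eqref{eq:omega} at $\nu=n_z$, and put $\Xi_1=\Xi+\beta s\,q/|q|^2$. We expand the square and use \eqref{eq:ibps} and $\beta^2+\beta|q|^2=n_z/2$. This gives
\begin{align}
\theta\,\frac{\bar\Xi\cdot A\Xi}{n_z}&\approx\theta\,\frac{\bar\Xi_1\cdot A\Xi_1}{n_z}+\theta\,\frac{q\cdot Aq}{|q|^2}\Big(\beta-\frac{s^2}{2|q|^2}\Big),\label{eq:sq1}\\
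\theta|q\cdot\Xi_1|^2&\approx\theta\Big(|q\cdot\Xi|^2+\frac{n_z}2s^2-\beta n_z|q|^2\Big).\label{eq:sq2}
\end{align}
For $A=1$, \eqref{eq:sq1} implies
\begin{equation}\label{eq:mode0}
\theta\Big(\frac{|\Xi|^2}{n_z}+\frac{s^2}{2|q|^2}\Big)\gtrsim\beta .
\end{equation}
If \eqref{eq:Sch} holds, we insert \eqref{eq:equi} into \eqref{eq:sq2} and obtain
\begin{equation}\label{eq:mode1}
\theta|q\cdot\Xi_1|^2\approx\frac{\omega^2}2\,\theta\,(s^2-S),\qquad\text{hence}\quad\theta s^2\gtrsim S .
\end{equation}
Since $A\ge\frac12\|A\|$ and $\omega^2\ge2n_z$, we have
$$\frac{\bar\Xi_1\cdot A\Xi_1}{n_z}\ge\frac{q\cdot Aq}{|q|^2}\,\frac{|q\cdot\Xi_1|^2}{\omega^2|q|^2}.$$
Combining this with \eqref{eq:sq1} and \eqref{eq:mode1}, the terms in $s^2$ cancel, and we get
\begin{equation}\label{eq:mode2}
\theta\,\frac{\bar\Xi\cdot A\Xi}{n_z}\gtrsim\frac{q\cdot Aq}{|q|^2}\Big(\beta-\frac S{2|q|^2}\Big).
\end{equation}

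\medskip\noindent{\bf Conclusion.}
The right sides of \eqref{eq:mode0}, \eqref{eq:mode1} and \eqref{eq:mode2} are nonnegative functions of $(t,\eps z,q,n_z)$. By \eqref{eq:twoblock}, we may replace $n_z$ by $|\psi(x)|^2$ in their averages. We can then let $K\to\infty$ and $a\uparrow1$ by monotone convergence. The angular average of $q\cdot Aq/|q|^2$ is $\frac13\Tr A$, and likewise for $B$.

In this way \eqref{eq:K1}, \eqref{eq:mode2} and \eqref{eq:vac} give \eqref{eq:kin}. Similarly, \eqref{eq:P1} and \eqref{eq:mode1} give \eqref{eq:pot}, after we use $m_\delta(S-\nu)\ge S-\nu$ and let $\delta\to0$.

For \eqref{eq:static}, add \eqref{eq:P1} with $B=1$ to \eqref{eq:K1} with $A=1$ and the weight $am_\delta$. Then use \eqref{eq:mode0} and the first identity in \eqref{eq:vac}, whose integrand is negative. Finally let $\delta\to0$ and $P\uparrow1$.
\end{proof}

\section{Convergence of the condensate}\label{sec:conv}

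We return to the variables $x_j$ and assume the hypotheses of Theorem \ref{thm:main}. Put
\begin{gather*}
\varrho=|u|^2,\qquad b=\nabla u/u,\qquad v=2\Im b,\qquad D=\nabla-b,\\
U=-\tfrac54J\varrho^{1/4},\qquad p(\nu)=-\tfrac14J\nu^{5/4}.
\end{gather*}
The function $p$ is the pressure of the Bogoliubov vacuum. By regularity, $u$ is bounded, the fields $b$ and $\nabla v$ are bounded and Lipschitz in $(t,x)$, and $\partial_t\varrho+\dv(\varrho v)=0$. The matrix $\nabla v$ is symmetric.

Let $\rho_N(t)$ be the density of $\gamma_{\Psi_N(t)}$. The energy is conserved, so \eqref{eq:apriori} holds at all times. For a smooth cutoff $\varphi$ this gives $|\frac d{dt}\int\varphi(x/L)\rho_N|\le C/L$. The densities are tight at time zero by \eqref{eq:init}. Hence the family $(\Psi_N(t))_{t\in[0,T]}$ is admissible. We work along a subsequence for which the limit $\mu_t$ exists.

\subsection{The relative energy}
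Define
$$\cR_N(t)=\frac{\av{T_1+W}}N-\int U\rho_N+\int p(\varrho).$$
For $\psi\in\gH\cap H^1$ let
$$\cQ(t,\psi)=\int\Big(|\psi|^{5/2}-\varrho^{5/4}-\tfrac54\varrho^{1/4}(|\psi|^2-\varrho)\Big)dx\ge0 .$$

\begin{lemma}[Relative energy]\label{lem:rel}
Along a subsequence, $\cR_N$ converges uniformly to a Lipschitz function $\cR$. We have $\cR(0)\le0$ and, for almost every $t$,
\begin{equation}\label{eq:rel}
\cR\ge\int\big(\|D\psi\|^2-J\cQ\big)d\mu_t,\qquad\dot\cR\le\Lambda\cR+C\int\cQ\,d\mu_t,
\end{equation}
with constants $\Lambda,C>0$ depending only on $u$.
\end{lemma}

\begin{proof}
The operator $D^*D+\Delta=iv\cdot\nabla+\dv b+|b|^2$ is of first order, and $Du=0$. By \eqref{eq:init} and the kinetic bound,
$$\limsup_{N\to\infty}\cR_N(0)\le\cE(u_0)-\|\nabla u_0\|^2-\int U\varrho+\int p(\varrho)=0.$$

Let $\mathsf h=-\Delta+U$. If $i\partial_t\varphi=\mathsf h\varphi$, then $f=\varphi/u$ solves $i(\partial_t+v\cdot\nabla)f=-\varrho^{-1}\dv(\varrho\nabla f)$. Differentiating $\|D\varphi\|^2=\int\varrho|\nabla f|^2$ gives the identity
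$$\partial_t(D^*D)+i[\mathsf h,D^*D]=-2D^*(\nabla v)D .$$
Write $H_N=\sum_j\mathsf h_j+Z$ with $Z=W-\sum_jU(x_j)$. Since $\mathsf h-D^*D$ equals $-iv\cdot\nabla$ plus a function,
$$\frac d{dt}\av{T_1+Z}=-2\av{T_{\nabla v}}+\Big\langle\partial_tZ+\sum_jv(x_j)\cdot\nabla_jZ\Big\rangle .$$
This is justified first for data in $H^2$, and then by density. Here $T_A$ and $W_B$ are extended linearly to matrix fields which need not be positive.

The Coulomb term is given by the Maxwell stress tensor. With $M=2\nabla v-\dv v$, integration by parts shows that
$$(v(x)-v(x'))\cdot\nabla G(x-x')=\int\nabla G(z-x)\cdot M(z)\nabla G(z-x')\,dz.$$
Thus $\sum_jv(x_j)\cdot\nabla_jW=W_M$. The continuity equation gives $(\partial_t+v\cdot\nabla)U=-p'(\varrho)\dv v$ and $\frac d{dt}\int p(\varrho)=\int(p(\varrho)-\varrho p'(\varrho))\dv v$. Therefore
\begin{equation}\label{eq:dR}
\dot\cR_N=\frac{\av{-2T_{\nabla v}+W_M}}N+\int\dv v\,\big(p(\varrho)+p'(\varrho)(\rho_N-\varrho)\big).
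\end{equation}

Fix $\Lambda$ so large that $\Lambda\pm M\ge1$ and that $A=\Lambda+2\nabla v$ satisfies $A\ge\frac12\|A\|$ and $A\ge1$. Lemma \ref{lem:red} with $\delta=1/2$ gives $\av{W_{\Lambda\pm M}}\ge-CN$, and $\av W\le CN$. Hence $\dot\cR_N$ is bounded, and a subsequence converges uniformly.

The first inequality in \eqref{eq:rel} is \eqref{eq:static}, applied on arbitrary subintervals. For the second, put $B=\Lambda-M$, so that
$$-2T_{\nabla v}+W_M=\Lambda(T_1+W)-T_A-W_B .$$
We have $\Tr A=3\Lambda+2\dv v$ and $\Tr B=3\Lambda+\dv v$. By \eqref{eq:kin} and \eqref{eq:pot}, on every subinterval $I$,
$$\liminf_{N\to\infty}\int_I\frac{\av{T_A+W_B}}N\,dt\ge-J\,\bE\int\Big(\Lambda+\frac{\dv v}4\Big)|\psi|^{5/2}.$$
We insert this in \eqref{eq:dR} and express $\av{T_1+W}$ through $\cR_N$. The remaining terms combine to the integral of $J(\Lambda+\frac14\dv v)$ times the integrand of $\cQ$. This proves \eqref{eq:rel}.
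\end{proof}

\subsection{Control of the density}
Because the nonlinearity is focusing, $\cR$ alone is not coercive. We add a term which measures the distance between the densities.

Let $\varphi_r(x)=c_r\exp(-\sqrt{1+|x/r|^2})$ have integral one, so that $|\nabla\varphi_r|\le\varphi_r/r$. Let $\|\cdot\|_x$ be the norm in $L^2(\varphi_r(x-y)\,dy)$, and put
$$\cF(t,\psi)=\int\big(\|\psi\|_x-\|u(t)\|_x\big)^2dx,\qquad w=|\psi|-|u(t)|.$$

\begin{lemma}[Coercivity]\label{lem:coer}
If $r$ is small enough, then for all normalized $\psi\in H^1$,
$$\|w\|^2+J\cQ\le\tfrac12\|D\psi\|^2+C\cF .$$
\end{lemma}

\begin{proof}
The diamagnetic inequality and $\nabla|u|=|u|\Re b$ give $\|\nabla w\|\le\|D\psi\|+C\|w\|$. By homogeneity, the integrand of $\cQ$ is at most $C(\varrho^{1/4}w^2+|w|^{5/2})$. The Gagliardo--Nirenberg inequality and $\|w\|\le2$ give $\int|w|^{5/2}\le C\|w\|^{5/4}\|\nabla w\|^{3/4}$. Hence
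$$J\cQ\le\tfrac14\|D\psi\|^2+C\|w\|^2 .$$
It is now enough to prove that $\|w\|^2\le C\cF+Cr^2\|\nabla w\|^2$, with $C$ independent of small $r$.

Fix $x$. Let $\bar w$ and $m$ be the means of $w$ and $|\psi|+|u|$ with respect to $\varphi_r(x-y)\,dy$. Put $\tau=\|w-\bar w\|_x$ and $d=|\|\psi\|_x-\|u\|_x|$. The mean of $w(|\psi|+|u|)$ is $\|\psi\|_x^2-\|u\|_x^2$, so
$$|\bar w|\,m\le(d+\tau)(\|\psi\|_x+\|u\|_x).$$
Since $\nabla\log|u|$ is bounded, $\|u\|_x\le Cm$ for small $r$. Also $|\bar w|\le m$, and therefore $\|\psi\|_x+\|u\|_x\le Cm+\tau$. If $\tau\le m$, we conclude that $|\bar w|\le C(d+\tau)$. If $\tau>m$, then $|\bar w|\le\tau$. In both cases $\|w\|_x^2\le C(d^2+\tau^2)$. We integrate over $x$ and use $\int\tau^2dx\le Cr^2\|\nabla w\|^2$.
\end{proof}

From now on $r$ is fixed. Put $m_N(x)=N^{-1}\sum_j\varphi_r(x-x_j)$.

\begin{lemma}[Evolution of the density]\label{lem:F}
For each $x$, the expectation $\av{m_N(x)^{1/2}}$ converges uniformly in $t$ to a function $\alpha_x(t)$. The function
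$$F(t)=2-2\int\alpha_x(t)\|u(t)\|_x\,dx$$
is absolutely continuous and $F(0)=0$. For almost every $t$,
$$F=\int\cF\,d\mu_t,\qquad|\dot F|\le C\int\big(\|D\psi\|^2+\cF\big)d\mu_t .$$
\end{lemma}

\begin{proof}
Let $\Phi$ be a polynomial. The interaction commutes with $\Phi(m_N(x))$, so the time derivative of $\av{\Phi(m_N(x))}$ involves only the current. It is bounded by \eqref{eq:apriori}. Hence $\av{\Phi(m_N(x))}$ converges uniformly in $t$. The limit equals $\int\Phi(\|\psi\|_x^2)\,d\mu_t$ almost everywhere, and its derivative is $\int\Phi'(\|\psi\|_x^2)j_x(\psi)\,d\mu_t$, where
$$j_x(\psi)=2\int\nabla_y[\varphi_r(x-y)]\cdot\Im(\bar\psi\nabla\psi)(y)\,dy .$$
Since $|j_x(\psi)|\le C\|\psi\|_x\|\nabla\psi\|_x$, these statements extend by approximation to $\Phi(m)=\sqrt{m+c}$, and then to $\Phi(m)=\sqrt m$. By \eqref{eq:init}, $\alpha_x(0)=\|u_0\|_x$.

Put $V_x(\psi)=j_x(\psi)/(2\|\psi\|_x)$. Then $\partial_t\|u\|_x=V_x(u)$. Moreover $\int j_x\,dx=0$ and $\int\|\psi\|_x^2dx=1$. It follows that $F=\int\cF\,d\mu_t$ and
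$$\dot F=2\iint\big(\|\psi\|_x-\|u\|_x\big)\big(V_x(\psi)-V_x(u)\big)\,dx\,d\mu_t .$$
We have $2\Im(\bar\psi\nabla\psi)=v|\psi|^2+2\Im(\bar\psi D\psi)$. With the bounded function $\mathsf v(y)=v(y)\cdot\nabla_y\log\varphi_r(x-y)$, this gives
$$V_x(\psi)=\frac{\av{|\psi|,\mathsf v|\psi|}_x}{2\|\psi\|_x}+O(\|D\psi\|_x).$$
The map $f\mapsto\av{f,\mathsf vf}_x/\|f\|_x$ is Lipschitz for the norm $\|\cdot\|_x$, with constant $3\|\mathsf v\|_\infty$. Hence $|V_x(\psi)-V_x(u)|\le C(\|w\|_x+\|D\psi\|_x)$. Thus $|\dot F|\le C\int(\|w\|^2+\|D\psi\|^2)\,d\mu_t$, and we conclude with Lemma \ref{lem:coer}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X=\cR+C_0F$. If $C_0$ is large, the first inequality in \eqref{eq:rel} and Lemma \ref{lem:coer} give
$$X\ge\frac12\int\|D\psi\|^2d\mu_t+F\ge0$$
almost everywhere. The second inequality in \eqref{eq:rel} and Lemmas \ref{lem:coer} and \ref{lem:F} give $\dot X\le CX$. Since $X(0)\le0$, Gronwall's lemma shows that $X\equiv0$. Hence $F\equiv0$ and $\cR\equiv0$ on $[0,T]$.

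It remains to obtain convergence at every time. Let $t_N\to t$. We regard $\Psi_N(t_N)$ as an admissible family which is constant in time, and pass to a subsequence with de Finetti measure $\mu$. By Lemma \ref{lem:F}, $\int\|\psi\|_x\,d\mu=\alpha_x(t)$ for all $x$. Hence $\int\cF(t,\psi)\,d\mu=F(t)=0$.

The coefficients $b(t_N)$ and $U(t_N)$ converge uniformly to $b(t)$ and $U(t)$. Inequality \eqref{eq:static}, which needs no evolution equation, and Lemma \ref{lem:coer} now give
$$0=\lim_{N\to\infty}\cR_N(t_N)\ge\int\big(\|D\psi\|^2-J\cQ\big)d\mu\ge\frac12\int\|D\psi\|^2d\mu .$$
Thus $\psi(x,e)=c_e\,u(t,x)$ for $\mu$-almost every $\psi$, with $|c_1|^2+|c_{-1}|^2=1$. This means that $\gamma_{\Psi_N(t_N)}\to|u(t)\rangle\langle u(t)|$ in trace norm. The argument applies to every subsequence and to every convergent sequence $(t_N)$, which proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:energy}]
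Since $\cR\equiv0$, the quantity $N^{-1}\av{T_1+W}$ converges to $-J\int|u|^{5/2}$. The lower bounds \eqref{eq:kin} and \eqref{eq:pot} with $A=B=1$ add up to this value. Both are therefore attained, on every time interval. Finally, \eqref{eq:main} and the kinetic bound give $N^{-1}\av{\sum_j-\Delta_j-T_1}\to\|\nabla u\|^2$.
\end{proof}

\appendix
\section{Construction of initial states}

We follow the construction of Dyson \cite{Dys} and Solovej \cite{Sol}.

\begin{proof}[Proof of Proposition \ref{prop:init}]
Write $u_0=\varphi e^{i\Theta}$ with $\varphi>0$ and $\nabla\Theta$ bounded. It is enough to treat $\varphi$. Indeed, if we then multiply the state by $\prod_je^{i\Theta(x_j)}$, the energy per particle changes by the expectation of a first-order operator, which tends to $\int|\nabla\Theta|^2\varphi^2$.

\medskip\noindent{\bf Step 1: a state in Fock space.}
Let $\mathbb H$ be the second quantization of \eqref{eq:Sch}, with the coupling constant $\eps=N^{-1/5}$ kept fixed. Let $\cN$ be the number operator. The bound $H_N\ge-CN$ and scaling give $N^{-1}\mathbb H\ge-C(\cN/N)^{7/5}$.

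Put $\mathsf a_0=(\mathsf a(\cdot,1)+\mathsf a(\cdot,-1))/\sqrt2$ and $\mathsf a_1=(\mathsf a(\cdot,1)-\mathsf a(\cdot,-1))/\sqrt2$. The charge density is $\mathsf a_0^\dagger\mathsf a_1+\mathsf a_1^\dagger\mathsf a_0$. Fix $0<c<1$. For the field $\mathsf a_0$ we take the coherent state of $\sqrt{cN}\varphi$. For $\mathsf a_1$ we take a quasi-free state with real density matrix $\gamma$ and real pairing matrix $\alpha$. The energy is
$$cN\|\nabla\varphi\|^2+\Tr(-\Delta\gamma)+c\,\eps N\Tr\big(\varphi(-\Delta)^{-1}\varphi\,(\gamma+\alpha)\big).$$

Let $g_{x,q}(x')=\eps^{-3/2}g_R((x'-x)/\eps)e^{iq\cdot x'/\eps}$, and define
$$\operatorname{Op}(\tau)=\eps^{-3}\iint\tau(x,q)\,|g_{x,q}\rangle\langle g_{x,q}|\,dx\,\db q .$$
Let $\tau\ge0$ be bounded, even in $q$, and compactly supported in $\R^3\times(\R^3\setminus\{0\})$. Choose $\gamma=\operatorname{Op}(\tau)$ and $\alpha=-\operatorname{Op}(\sqrt{\tau(1+\tau)})$. The map $\operatorname{Op}$ preserves positivity of matrix-valued symbols, and $\operatorname{Op}(1)=1$. Hence
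$$\begin{pmatrix}\gamma&\alpha\\\alpha&1+\gamma\end{pmatrix}\ge0,$$
and the quasi-free state exists.

As $N\to\infty$ and then $R\to\infty$, the energy divided by $N$ tends to
$$c\|\nabla\varphi\|^2+\iint\Big(|q|^2\tau+\frac{c\varphi(x)^2}{|q|^2}\big(\tau-\sqrt{\tau(1+\tau)}\big)\Big)dx\,\db q .$$
In the interaction term, the first limit follows from the Hardy--Littlewood--Sobolev inequality and dominated convergence. The minimum of the integrand over $\tau\ge0$ is $\beta-\nu/(2|q|^2)$ with $\nu=c\varphi(x)^2$. By \eqref{eq:vac}, the infimum of the whole expression is $\cE(\sqrt c\,\varphi)$.

Given $\kappa>0$, we can thus fix $c\in(1-\kappa,1)$, $\tau$ and $R$ so that the energy is at most $N(\cE(\varphi)+\kappa)$ for large $N$. By Wick's theorem, the number of particles in the field $\mathsf a_1$ has second moment $O(\eps^{-6})=o(N^2)$.

\medskip\noindent{\bf Step 2: fixing the particle number.}
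Let $\cN_+$ count the particles whose spatial wave function is orthogonal to $\varphi$. For each fixed $L$, the operator
$$N^{-1}\mathbb H+L(\cN/N-c)^2+L\,\cN_+/N$$
commutes with $\cN$. In our state its expectation is at most $\cE(\varphi)+2\kappa$ for large $N$. The same bound therefore holds for some normalized vector with a definite particle number $N'$.

If $L$ is large, the lower bound on $\mathbb H$ forces $|N'/N-c|\le1-c$ and $\av{\cN_+}\le\kappa N$ for this vector. In particular $(1-2\kappa)N\le N'\le N$. We approximate the vector in $H^1$ by a compactly supported one. We then add $N-N'$ particles in wide, distant and disjoint wave packets, at an arbitrarily small cost in energy, and symmetrize.

The resulting state in $\gH^N$ has energy at most $N(\cE(\varphi)+3\kappa)$ and satisfies $\av{\varphi,\gamma_\Psi\varphi}\ge1-4\kappa$. Letting $\kappa\to0$ slowly with $N$ proves the proposition.
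\end{proof}

\end{document}
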